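\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\MSF}{\operatorname{MSF}}
\setlist{itemsep=1pt,topsep=3pt}

\title{Deterministic Parallel Batch-Dynamic Minimum Spanning Forest\\ in $O(\log^3 n)$ Work per Update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maintaining a minimum spanning forest (MSF) under edge updates is a basic dynamic graph problem, and it underlies dynamic single-linkage clustering. We give a deterministic parallel algorithm that processes a batch of $k$ edge insertions or deletions in $O(k\log^3 n)$ amortized work and $O(\log^2 n\,(\log\log n)^4)$ worst-case span. The previous parallel algorithm, by Tseng, Dhulipala, and Shun, is randomized and takes $O(k\log^6 n)$ expected amortized work and $O(\log^3 n\log k)$ span. Our result answers both of their questions about improving these bounds.

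The work bound is new even for sequential algorithms. On one processor we obtain $O(\log^3 n)$ amortized update time, improving the $O(\log^4 n/\log\log n)$ bound of Holm, Rotenberg, and Wulff-Nilsen.
\end{abstract}

\section{Introduction}

Hierarchical agglomerative clustering (HAC) builds a hierarchy by repeatedly merging the two most similar clusters. Under single linkage, this hierarchy is encoded by a minimum spanning forest (MSF) of the graph with negated similarities~\cite{GR69}. To cluster a changing graph it therefore suffices to maintain its MSF. When updates arrive quickly, one wants a \emph{batch-dynamic} algorithm, which handles many updates at once in parallel.

Holm, de Lichtenberg, and Thorup (HDT) maintain an MSF sequentially in $O(\log^4 n)$ amortized time per update~\cite{HDT01}. To our knowledge, the only later improvement of this bound is by a factor of $\log\log n$~\cite{HRW15}. Tseng, Dhulipala, and Shun~\cite{TDS22} parallelized the HDT algorithm at the price of an extra $\log^2 n$ factor in work. They left two questions about its complexity. (1) Can a parallel algorithm achieve $O(\log^4 n)$ work per update? (2) Can it achieve the $O(\log^3 n)$ span known for batch-dynamic connectivity~\cite{AABD19}?

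We give one deterministic algorithm that goes below both targets (Table~\ref{tab:results}).

\begin{table}[h]\centering\small
\begin{tabular}{lll}
\toprule
Algorithm & Amortized work per update & Span per batch of $k$ updates\\
\midrule
Holm, de Lichtenberg, Thorup~\cite{HDT01} & $O(\log^4 n)$ & sequential\\
Holm, Rotenberg, Wulff-Nilsen~\cite{HRW15} & $O(\log^4 n/\log\log n)$ & sequential\\
Tseng, Dhulipala, Shun~\cite{TDS22} & $O(\log^6 n)$ expected & $O(\log^3 n\log k)$ w.h.p.\\
Theorem~\ref{thm:main} & $O(\log^3 n)$ & $O(\log^2 n\,(\log\log n)^4)$\\
\bottomrule
\end{tabular}
\caption{Amortized bounds for fully dynamic MSF.}\label{tab:results}
\end{table}

All three earlier algorithms keep $O(\log n)$ decremental MSF structures. A deletion may produce a replacement edge in every one of them. Each of these edges is reinserted into the smallest structure and may then pass through all the others, so one deletion causes $O(\log^2 n)$ edge initializations.

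We avoid the reinsertions. Our structures represent nested subgraphs, and each hands its replacement edge directly to the next. The receiving graph already contained that edge implicitly as a non-tree edge, so it remains decremental. The HDT decremental structure cannot accept such an edge as it stands. We replace its history-dependent edge levels by levels that are determined by the graph and a fixed base forest, so the new edge has a well-defined place. These levels are also monotone along the nested subgraphs, which lets us overlap all $O(\log^2 n)$ replacement searches in time.

The paper makes the following contributions.
\begin{itemize}
\item We maintain the MSFs of $O(\log n)$ nested graphs under batches of deletions, using $O(\log n)$ parallel rounds per batch (Section~\ref{sec:dec}).
\item We derive a deterministic batch-dynamic MSF algorithm with the bounds of Table~\ref{tab:results} and $O(m+n\log^2 n)$ space (Section~\ref{sec:full}).
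\item As consequences, we obtain a sequential MSF algorithm with $O(\log^3 n)$ amortized update time and a faster algorithm for dynamic single-linkage HAC (Corollaries~\ref{cor:seq} and~\ref{cor:hac}).
\end{itemize}
We do not reach the $O(\log^2 n)$ work per update that is known for connectivity.

\section{Related work}

\paragraph{Sequential dynamic MSF.}
The HDT bound combines an $O(\log^2 n)$ decremental algorithm with a reduction based on one of Henzinger and King~\cite{HK97}. Holm et al.~\cite{HRW15} keep this reduction and rebalance the costs of the decremental algorithm. Meierhans, Probst Gutenberg, and Yeh~\cite{MPY26} recently obtained polylogarithmic \emph{worst-case} update time with a randomized sequential algorithm. Their main theorem does not specify the exponent, and their guarantee is incomparable to ours. The cell-probe lower bound is $\Omega(\log n)$~\cite{PD06}.

\paragraph{Parallel batch-dynamic algorithms.}
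Acar et al.~\cite{AABD19} solve connectivity in $O(\log^2 n)$ expected amortized work per update and $O(\log^3 n)$ span with high probability (w.h.p.). Anderson et al.~\cite{ABT20} solve incremental MSF. Anderson and Blelloch~\cite{AB23} derandomize both results using deterministic batch-dynamic trees. The closest work to ours is~\cite{TDS22}, whose extra $\log^2 n$ factor comes from quantile summaries used to fetch light edges.

\paragraph{Dynamic HAC.}
Tseng et al.~\cite{TDS22} also prove conditional polynomial lower bounds for complete, average, and weighted average linkage. We consider only single linkage.

\paragraph{Techniques we build on.}
Charging an inspected edge to a decrease of its level is the idea of HDT. Grouping edges into sets of geometrically growing capacity is the logarithmic method~\cite{BS80}, which the earlier reductions also use. Passing only an MSF from one structure to the next is the principle of sparsification~\cite{EGIN97}, and hierarchies that forward few changes per update are also central in~\cite{MPY26}. Acar et al.~\cite{AABD19} interleave Bor\r{u}vka steps with searches of growing size, and Chong et al.~\cite{CHL01} overlap Bor\r{u}vka phases in a static algorithm. Our schedule draws on both ideas.

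\section{Preliminaries}

\paragraph{Graphs.}
The graph $G$ is simple and has a fixed set $V$ of $n\ge16$ vertices and currently $m$ edges. Ties between weights are broken by endpoints, so MSFs are unique. We identify subgraphs with edge sets. An edge \emph{leaves} a vertex set if exactly one of its ends is in the set. Logarithms are binary, and
\[
\Lambda=\lceil\log n\rceil,\qquad L=2\Lambda,\qquad \Gamma=\log n\,(\log\log n)^4 .
\]
We use two standard facts. First, $\MSF(A\cup A')=\MSF(A\cup\MSF(A'))$. Second, when $k$ edges are deleted, the surviving MSF edges stay in the MSF and at most $k$ edges join it.

\paragraph{Parallel model.}
As in~\cite{TDS22}, we measure work and span with arbitrary forking and concurrent reads and writes.

\paragraph{Parallel primitives.}
We use the following deterministic results on inputs of size $N\le n^{O(1)}$.
\begin{itemize}
\item Sorting~\cite{Cole88} and static MSF~\cite{CHL01} take $O(N\log N)$ work and $O(\log N)$ span.
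\item A 2-3 tree supports $k$ insertions, deletions, or lookups in $O(k\log n)$ work and $O(\log n)$ span~\cite{PVW83}. We store all sets in such trees.
\item The $r$ marked entries of an array can be moved to an array of length $O(r)$ in $O(N)$ work and $O(\log\log N)$ span~\cite{GZ95}.
\item For any constant $\varepsilon>0$, an element whose rank is within $\varepsilon N$ of a given rank can be found in $O(N)$ work and $O((\log\log N)^4)$ span~\cite{CHR93}.
\item A rake-compress (RC) tree of a bounded-degree forest on $N$ vertices can be maintained in $O(N)$ space under $k$ links and cuts in $O(k\log(1+N/k))$ work and $O(\log N\log\log N)$ span~\cite{AB23}. It represents each component by a tree of height $O(\log N)$ and constant degree. Each node represents a connected part of the forest with at most two boundary vertices, and it stores aggregates computed from its children.
\end{itemize}

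\section{Parallel decremental MSF}\label{sec:dec}

This section handles deletions in all the nested graphs at once. Section~\ref{sec:full} adds insertions.

\subsection{Background}

In the HDT decremental algorithm, each edge has a level, and we number levels so that edges of level at most $j$ form components of at most $2^j$ vertices. After a tree edge is deleted, the levels are searched from the bottom up. At each level the edges of the smaller piece are inspected from light to heavy, and those that fail to reconnect the pieces move down a level.

This search can go wrong if a non-tree edge is later added at the top level. Take a tree path $a,b,c,d$ and a non-tree edge $ad$, all at level $2$. Add a non-tree edge $ac$, lighter than $ad$, at a higher level. If $bc$ is now deleted, the search returns $ad$ instead of $ac$. The levels defined next prevent this.

\subsection{Layers and levels}

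The edges of $G$ are partitioned into sets $E_0,\dots,E_L$. \emph{Layer} $i$ is responsible for the graph $H_i=E_i\cup\dots\cup E_L$ and its forest $F_i=\MSF(H_i)$. Thus $F_0=\MSF(G)$. With $F_{L+1}=\emptyset$, we have $F_i=\MSF(E_i\cup F_{i+1})$.

Each layer has a forest $B_i$ of \emph{base edges}, subject to
\begin{equation}\label{eq:base}
B_i\subseteq F_i\quad\text{for all $i$},\qquad B_L\subseteq\dots\subseteq B_1\subseteq B_0 .
\end{equation}
Deleting an edge removes it from every $B_i$, which preserves \eqref{eq:base}. The \emph{stored edges} of layer $i$ are
\[
X_i=(E_i\cup F_{i+1})\setminus B_i .
\]
Let $f=\{x,y\}\in H_i\setminus B_i$. The \emph{side} $C_i(f,x)$ is the vertex set of the component of $x$ in the graph formed by $B_i$ and the edges of $H_i$ lighter than $f$. Define
\[
C_i(f)=C_i(f,x)\cup C_i(f,y),\qquad \ell_i(f)=\lceil\log|C_i(f)|\rceil\in\{1,\dots,\Lambda\}.
\]
We call $\ell_i(f)$ the \emph{level} of $f$. It is defined whether or not $f$ is stored. For $0\le j\le\Lambda$, let $T_{i,j}$ consist of $B_i$ and the edges of $F_i\setminus B_i$ of level at most $j$. Its components are the \emph{$j$-clusters} of layer $i$. We omit the layer subscript when the layer is fixed.

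\begin{lemma}\label{lem:sides}
Let $f,h\in H_i\setminus B_i$, and let $x$ be an end of $f$.
\begin{enumerate}[label=(\alph*)]
\item Each side of $f$ is spanned by a subtree of $F_i$ whose non-base edges are lighter than $f$. The two sides differ if and only if $f\in F_i$.
\item If $h$ is lighter than $f$ and $C_i(h)$ meets $C_i(f,x)$, then $C_i(h)\subseteq C_i(f,x)$, and so $\ell_i(h)\le\ell_i(f)$.
\item If $f\in F_i$, then $f$ has a side such that every lighter non-base edge incident to it has level less than $\ell_i(f)$.
\item If $\ell_i(f)=j$, then $C_i(f)$ lies in one $j$-cluster, and that cluster has at most $2^j$ vertices.
\item Deleting edges can only shrink sides and levels. If $f\in H_{i+1}$, then $C_{i+1}(f,x)\subseteq C_i(f,x)$ and $\ell_{i+1}(f)\le\ell_i(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A non-tree edge can be replaced by its tree path, whose edges are lighter, and base edges are tree edges. This gives the first claim. If $f\in F_i$, the sides lie in different components of $F_i-f$. Otherwise the tree path of $f$ joins them.

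(b) The set $C_i(h)$ is connected by base edges and edges lighter than $f$.

(c) The smaller side has at most $2^{\ell_i(f)-1}$ vertices. Apply (b).

(d) The first claim follows from (a) and (b). Let $g$ be the heaviest edge among $f$ and the non-base tree edges of the cluster. The cluster is contained in $C_i(g)$, and $\ell_i(g)\le j$.

(e) In both cases the graph defining one side is a subgraph of the graph defining the other. The second case uses \eqref{eq:base}.
\end{proof}

The next lemma finds the level of an edge that a layer does not yet store.

\begin{lemma}\label{lem:lookup}
Let $r\in H_i\setminus F_i$ have an end $x$, and let $K_j$ be the $j$-cluster of $x$. Let $\mu_j$ be the lightest stored edge of level $j$ incident to $K_{j-1}$, if there is one. Then $\ell_i(r)$ is the maximum of $\lceil\log|K_0|\rceil$ and all $j$ for which $\mu_j$ is lighter than $r$.
\end{lemma}
\begin{proof}
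Clearly $K_0\subseteq C(r)$. Suppose $\mu_j$ is lighter than $r$. A tree edge leaving $C(\mu_j)$ is non-base and heavier than $\mu_j$, so its level is at least $j$ by Lemma~\ref{lem:sides}(b). Hence $x\in K_{j-1}\subseteq C(\mu_j)$, and the same lemma gives $j\le\ell(r)$.

Conversely, assume $C(r)\ne K_0$ and let $j=\ell(r)$. The heaviest non-base tree edge $h$ inside $C(r)$ has $C(h)=C(r)$, so its level is $j$. Thus $C(r)$ is not contained in $K_{j-1}$, and some tree edge inside $C(r)$ leaves $K_{j-1}$. That edge is stored, is lighter than $r$, and has level exactly $j$. So $\mu_j$ is lighter than $r$.
\end{proof}

\subsection{Finding light edges}

An \emph{item} is a pair $(f,x)$ consisting of an edge and one of its ends. It is located at $x$. Items are ordered by the weight of $f$ and then by $x$.

\begin{lemma}\label{lem:forest}
A forest on $V$ with $N\le n^2$ items can be stored in $O(n+N)$ space so as to support:
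\begin{enumerate}[label=(\alph*)]
\item $k$ links, cuts, item insertions, or item removals in $O(k\log n)$ work and $O(\Gamma)$ span;
\item finding an identifier, the size, and the lightest item of a vertex's component in $O(\log n)$ work;
\item listing in order the $b\le n^{O(1)}$ lightest items of a component (all of them, if there are fewer) in $O(b\log n)$ work and $O(\Gamma)$ span.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace each vertex by a path with one node for the vertex and one for each incident forest edge. This gives a bounded-degree forest on $O(n)$ nodes, which we keep in an RC tree. Sorting and pointer jumping translate $k$ links and cuts into $O(k)$ links and cuts of this forest. Hang a 2-3 tree of the items located at each vertex below that vertex.

The combined tree has constant degree and height $O(\log n)$. Each node records the number of original vertices below it and its \emph{key}, the lightest item below it. After items change, keys are recomputed bottom-up along the affected paths. This gives (a) and (b).

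For (c), keep an array of length $O(b)$ of nodes whose subtrees are disjoint and together contain the $b$ lightest items. Start with the root. In one step, replace every internal node by its children that have keys. Pad the array with dummy keys heavier than all items. Use approximate selection to find a key of rank between $b$ and $3b$. Discard the dummies and all heavier nodes, and compact the array.

Keys are distinct, so a node above one of the $b$ lightest items has one of the $b$ smallest keys and survives. A step takes $O(b)$ work and $O((\log\log n)^4)$ span. After $O(\log n)$ steps only items remain, and we sort them.
\end{proof}

We keep every $T_{i,j}$ in this structure, with the ends of the stored edges of level $j$ as its items. We also keep a copy $\bar T_{i,j}$ whose items are the ends of the stored edges of level $j+1$. The copies are frozen during a batch and brought up to date at its end. During a batch they therefore identify the old clusters. By Lemma~\ref{lem:lookup}, they also give the old level of any old non-tree edge in $O(\log^2 n)$ work and $O(\log n)$ span.

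\subsection{Parallel batch-decremental MSF}\label{sec:delete}

Let $D$ be a batch of $k$ deleted edges. Primed symbols refer to the graphs after the deletion. The symbols $F_i,X_i,C_i,\ell_i$ and the word \emph{cluster} refer to the state before it. The replacement edges of layer $i$ are $R_i=F_i'\setminus F_i$. We have
\[
|R_i|\le k,\qquad X_i'=(X_i\setminus D)\cup R_{i+1},\qquad R_{i+1}\subseteq H_i\setminus F_i .
\]

\paragraph{Working state.}
An edge of $F_i'$ is \emph{found} once the algorithm knows that it is in $F_i'$. Initially the found edges are $F_i\setminus D$. An edge of $X_i'$ is \emph{present} in layer $i$ if it is in $X_i\setminus D$ or has been found in layer $i+1$.

Every $f\in X_i'$, present or not, has a \emph{working level} $\lambda_i(f)$. It starts as $\ell_i(f)$ and may later be \emph{lowered}. During the batch, $T_{i,j}$ consists of $B_i'$ and the found non-base edges of working level at most $j$. Its items are the ends of the present edges of working level $j$.

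An edge $f\in X_i'$ is \emph{settled} if it is present, $\lambda_i(f)=\ell_i'(f)$, and it is either found or outside $F_i'$. Our goal is to settle every edge.

\paragraph{Tasks.}
There is a \emph{task} $\sigma=(i,j)$ for each $0\le i\le L$ and $1\le j\le\Lambda$. Write $(i',j')\prec(i,j)$ if the two tasks differ, $i'\ge i$, and $j'\le j$. The \emph{depth} of $\sigma$ is $d(\sigma)=(L-i)+(j-1)$.

Each component of $T_{i,j}$ is \emph{active} or \emph{inactive}. Initially the active components are those containing an endpoint of $D$. We will see that only components of equal status ever merge, and the merged component inherits that status. A task represents its active components by a list of vertices, from which it removes duplicates at the start of each round.

The \emph{anchor} of an active component is the location of its lightest item, or any of its vertices if it has no item. An active component of $\sigma$ is \emph{blocked} if it contains the anchor of an active component of some task $\pi\prec\sigma$.

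\paragraph{The algorithm.}
First remove $D$ from all sets and working forests. Then execute rounds $t=0,1,\dots$ until every task has started and no component is active. Task $\sigma=(i,j)$ runs in the rounds $t\ge24\,d(\sigma)$, with budget
\[
b=\lceil\beta_\sigma(t)\rceil,\qquad \beta_\sigma(t)=(8/7)^{\,t-24\,d(\sigma)} .
\]
It performs the following step on each of its unblocked active components $Y$. All steps read the state at the start of the round, and their changes are applied at its end.
\begin{enumerate}
\item Fetch the $b$ lightest present edges of working level $j$ incident to $Y$, or all of them if there are fewer. (It suffices to list $2b$ items.) Call them $f_1,f_2,\dots$ in increasing order of weight.
\item Let $s_p$ be the total size of the components of $T_{i,j-1}$ that contain an end of one of $f_1,\dots,f_p$. The \emph{stopper} is the first $f_p$ that leaves $Y$ or has $s_p>2^{j-1}$.
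\item Lower each $f_p$ before the stopper to working level $\lceil\log s_p\rceil$. If there is no stopper, do this for all fetched edges.
\item Distinguish four cases.
\begin{enumerate}
\item The stopper leaves $Y$. Then $Y$ \emph{hooks}: the stopper becomes found and keeps working level $j$. If $i>0$, it becomes present in layer $i-1$, at its old level $\ell_{i-1}$ as given by Lemma~\ref{lem:lookup}.
\item The stopper does not leave $Y$. If $Y$ is the only active component of $\sigma$ in its $j$-cluster, deactivate $Y$. Otherwise $Y$ \emph{waits}.
\item There is no stopper and fewer than $b$ edges were fetched. Deactivate $Y$.
\item There is no stopper and $b$ edges were fetched. We call $Y$ \emph{productive}.
\end{enumerate}
\end{enumerate}

\paragraph{Invariants.}
We show that the following hold in every layer at the start of every round.
\begin{enumerate}[label=(I\arabic*)]
\item Found edges belong to $F'$. Lowered edges are settled, so every unsettled edge has $\lambda=\ell$.
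\item If $h,f\in X'$, $h$ is lighter than $f$, and $C'(h)$ meets $C'(f)$, then $\lambda(h)\le\lambda(f)$.
\item Every found non-base edge $h$ has a side $C'(h,y)$ such that all lighter edges of $X'$ incident to it have working level less than $\lambda(h)$.
\item No unsettled edge of working level at most $j$ is incident to an inactive component of $T_{i,j}$.
\item An active component of $T_{i,j}$ lies in one $j$-cluster. No edge incident to it has been lowered from a level above $j$.
\end{enumerate}
The next two lemmas assume these invariants. The first shows that a single anchor lies close, in the order of weights, to every relevant edge of its component.

\begin{lemma}\label{lem:anchor}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $f$ be a present edge of working level $j$ with an end $x$ in an active component $Y$ of $T_{i,j}$. The anchor of $Y$ lies in $C_i'(f)$. If $f$ is not found, it lies in $C_i'(f,x)$.
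\item If $f\in R_i$ is not yet found in layer $i$, then each side $C_i'(f,x)$ contains the anchor of an active component of a task $(i',j')$ with $i'\ge i$ and $j'\le\ell_i(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $(g,y)$ be the lightest item of $Y$, so $g$ is no heavier than $f$. Suppose the heaviest non-base edge $h$ on the path from $x$ to $y$ in $Y$ is heavier than $f$. Then one side of $h$ contains $x$ and the other contains $y$. Both sides are thus incident to a lighter edge of working level $j\ge\lambda(h)$, contradicting (I3). So the path uses only base edges, edges lighter than $f$, and possibly $f$ itself if $f$ is found.

(b) We use downward induction on $i$. The edge $f$ is unsettled, so its working level is $j=\ell_i(f)$. If $f$ is present, the component of $x$ in $T_{i,j}$ is active by (I4), and (a) applies. Otherwise $f\in R_{i+1}$ is not yet found in layer $i+1$. The claim then follows from the induction hypothesis and Lemma~\ref{lem:sides}(e).
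\end{proof}

Fix an unblocked active component $Y$ of task $(i,j)$. Call an edge of $X'$ \emph{relevant} if it is incident to $Y$ and has working level at most $j$. Call a relevant edge \emph{early} if no lighter relevant edge leaves $Y$. These definitions include edges that are not present.

\begin{lemma}\label{lem:step}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every relevant edge of working level less than $j$ is settled.
\item Every early edge $f$ is present and satisfies $C'(f,x)\subseteq Y$ for each of its ends $x\in Y$.
\item If a relevant edge leaves $Y$, then the lightest such edge $g$ is present, has working level $j$, and is an edge of $F'$ that is not yet found.
\item If none of $f_1,\dots,f_p$ leaves $Y$, then these edges are early and $|C'(f_p)|=s_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $j=1$ there is no such edge. For $j>1$, every component of $T_{i,j-1}$ inside $Y$ is inactive, since $Y$ is unblocked. Apply (I4).

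(b) If $C'(f,x)\not\subseteq Y$, then a non-base edge of $F'$ inside $C'(f,x)$ leaves $Y$. This edge is lighter than $f$ and is relevant by (I2), a contradiction.

Now suppose $f$ is not present. Then $f\in R_{i+1}$ is not found in layer $i+1$, and $\ell_{i+1}(f)\le\ell_i(f)\le j$. By Lemma~\ref{lem:anchor}(b), the set $C'_{i+1}(f,x)\subseteq C_i'(f,x)\subseteq Y$ contains an anchor of a preceding task. So $Y$ is blocked, a contradiction.

(c) The edge $g$ is early. By (b) it is present and its two sides differ, so $g\in F'$. It is not found, since it leaves a component of $T_{i,j}$. Hence it is unsettled, and (a) gives $\lambda(g)=j$.

(d) By (c), if $g$ were lighter than $f_p$, it would be one of $f_1,\dots,f_p$. So these edges are early, and $C'(f_p)\subseteq Y$ by (b).

The sets $C'(f_1),\dots,C'(f_p)$ all contain the anchor of $Y$, so they all lie in $C'(f_p)$ by Lemma~\ref{lem:sides}(b). An edge of $T_{i,j-1}$ leaving $C'(f_p)$ would be non-base and heavier than $f_p$, contradicting (I2). Thus every component counted in $s_p$ lies in $C'(f_p)$.

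Conversely, $C'(f_p)$ is spanned by edges of $F'$ that are base edges or no heavier than $f_p$. These edges have both ends in $Y$, which is a subtree of $F'$, so they are edges of $Y$. Each is therefore in $T_{i,j-1}$ or among $f_1,\dots,f_p$. Hence every vertex of $C'(f_p)$ is counted in $s_p$.
\end{proof}

\begin{lemma}\label{lem:inv}
Invariants (I1)--(I5) hold at the start of every round. An active component never merges with an inactive one.
\end{lemma}
\begin{proof}
\emph{First round.} Invariants (I1) and (I5) are immediate. Since sides only shrink, (I2) and (I3) follow from Lemma~\ref{lem:sides}(b) and~(c) for the old graph.

For (I4), an inactive component $Y$ of $T_{i,j}$ is an entire $j$-cluster containing no endpoint of $D$. Let $f\in X_i'$ be incident to $Y$ with $\ell_i(f)\le j$. Then $C_i(f)\subseteq Y$ by Lemma~\ref{lem:sides}(d). So the sides of $f$ do not change, and neither do its level and its membership in the MSF. Moreover $f\notin R_{i+1}$: otherwise its path in $F_{i+1}$, which lies in $C_{i+1}(f)\subseteq C_i(f)$, would contain an edge of $D$. Thus $f$ is settled.

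Now assume the invariants, and consider a step on a component $Y$ of task $(i,j)$.

\emph{Lowering.} By Lemma~\ref{lem:step}(d), a lowered edge $f$ receives level $\ell'(f)$. It has both ends in $Y$, so it is already found if it belongs to $F'$. Hence it becomes settled.

Any lighter edge of $X'$ incident to $C'(f)\subseteq Y$ is relevant by (I2), and therefore early. By Lemma~\ref{lem:step}(a) and~(b), it is already settled or is lowered together with $f$. After the round, all these edges thus have $\lambda=\ell'$. Lemma~\ref{lem:sides}(b) and~(c), applied to the new graph, give (I2) with $f$ as the heavier edge and (I3) for $f$. Lowering the lighter edge in (I2) or (I3) cannot violate them.

\emph{Hooking.} A stopper that leaves $Y$ is the edge $g$ of Lemma~\ref{lem:step}(c), so $g\in F'$. One side of $g$ lies in $Y$. Every lighter edge of $X'$ incident to this side is relevant by (I2), and hence early and present. Those of working level $j$ are lowered in this step. This gives (I3) for $g$. Making $g$ present in the next layer changes no working level.

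\emph{Deactivation.} We first show that no relevant edge leaves a deactivated component $Y$. In case 4(c), this follows from Lemma~\ref{lem:step}(c). In case 4(b), suppose the edge $g$ of that lemma exists. It is unsettled, so $\ell(g)=j$, and the component at its other end is active by (I4). That component is in the same $j$-cluster as $Y$ by Lemma~\ref{lem:sides}(d) and (I5). Then $Y$ would wait.

So all relevant edges are early and present, and those in $F'$ are found. Those of working level less than $j$ are settled. The others are lowered in this step unless there is a stopper $f_p$ and they are at least as heavy as $f_p$. For such an edge $f$, the sets $C'(f)$ and $C'(f_p)$ share the anchor. Hence $|C'(f)|\ge|C'(f_p)|>2^{j-1}$, and $\ell'(f)=j=\lambda(f)$. All relevant edges are therefore settled, as (I4) requires.

\emph{Merging.} The forest $T_{i,j}$ gains edges in two ways. A hook of level at most $j$ is unsettled at the start of the round. By (I4) it joins two active components, and by the preceding argument neither is deactivated in this round. Its ends lie in one $j$-cluster by Lemma~\ref{lem:sides}(d).

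An edge lowered from a level $j''>j$ lies inside an unblocked component of $T_{i,j''}$. All components of $T_{i,j}$ in that component are inactive, so the edge touches only inactive ones. Finally, settled edges stay settled, and unsettled edges keep their working level. Thus (I4) and (I5) are preserved.
\end{proof}

Let $\delta=\sum_i\sum_{f\in X_i'}\bigl(\ell_i(f)-\ell_i'(f)\bigr)$ be the total decrease of levels in the batch.

\begin{theorem}\label{thm:dec}
The algorithm updates all layers after a batch of $k$ deletions in $O(k\log^3 n+\delta\log n)$ work and $O(\Gamma\log n)$ span. At most $k$ edges join each $F_i$ and each $X_i$.
\end{theorem}
\begin{proof}
When the algorithm stops, every component of every $T_{i,\Lambda}$ is inactive. By (I4) all edges are settled, so the forests and levels are correct.

\emph{Progress of one task.} Let a running task $\sigma=(i,j)$ have $a_\sigma(t)$ active components at the start of round $t$. Suppose $p_\sigma(t)$ of them are productive and $q_\sigma(t)$ are blocked.

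A waiting component has more than $2^{j-1}$ vertices. Its stopper has old level $j$ by (I5), so its cluster has at most $2^j$ vertices by Lemma~\ref{lem:sides}(d). The cluster therefore contains only one waiting component, and it also contains an active component that does not wait. Hence at most half of the active components wait, and at least $a_\sigma(t)/2-p_\sigma(t)-q_\sigma(t)$ of them hook or are deactivated.

Each hooking edge is chosen by at most two components, and found edges form a forest. It follows that
\begin{equation}\label{eq:count}
a_\sigma(t+1)\le\tfrac34a_\sigma(t)+\tfrac12p_\sigma(t)+\tfrac12q_\sigma(t).
\end{equation}
An anchor blocks at most one component of $\sigma$, so $q_\sigma(t)\le\sum_{\pi\prec\sigma}a_\pi(t)$.

\emph{Total budget.} Let $M_\sigma(t)=\beta_\sigma(t)a_\sigma(t)$, and let $M(t)$ be its sum over the running tasks. Put $\eta=(7/8)^{24}<1/20$. Multiplying \eqref{eq:count} by $\beta_\sigma(t+1)$ gives
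\[
M_\sigma(t+1)\le\tfrac67M_\sigma(t)+\tfrac47\beta_\sigma(t)p_\sigma(t)+\tfrac47\sum_{\pi\prec\sigma}\eta^{\,d(\sigma)-d(\pi)}M_\pi(t).
\]
For a given $\pi$, at most $u+1$ tasks $\sigma\succ\pi$ have $d(\sigma)-d(\pi)=u$. Also
\[
\sum_{u\ge1}(u+1)\eta^u=(1-\eta)^{-2}-1<\tfrac18 .
\]
A productive component lowers at least $\beta_\sigma(t)$ edges. A task starts with $\beta_\sigma=1$ and at most $2k$ active components. Let $P(t)$ be the number of edges lowered in round $t$, and let $N(t)$ be the number of tasks starting in that round. Then
\[
M(t+1)\le\tfrac{13}{14}M(t)+P(t)+2kN(t+1).
\]
We have $M(0)\le2kN(0)$ and $\sum_tP(t)\le\delta$. Summing over any initial sequence of rounds yields
\begin{equation}\label{eq:budget}
\sum_tM(t)\le14\bigl(\delta+2k(L+1)\Lambda\bigr).
\end{equation}

\emph{Number of rounds.} The right side of \eqref{eq:budget} is $n^{O(1)}$. All depths are less than $3\Lambda$. So if some component is active in a round $t\ge72\Lambda$, then $M(t)\ge(8/7)^{t-72\Lambda}$. Hence there are $O(\log n)$ rounds.

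\emph{Work.} By Lemma~\ref{lem:forest} and sorting, a step with budget $b$ costs $O(b\log n)$. Maintaining the lists and grouping the active components by cluster costs $O(\log n)$ per list entry.

To detect blocking, we look up each anchor of a task $\pi$ in every running task $\sigma\succ\pi$. There are $O\bigl(1+(t-24\,d(\pi))^2\bigr)=O(\beta_\pi(t))$ such tasks. Thus the searches cost $O(\log n\sum_tM(t))$ in total, which is within the claimed bound by \eqref{eq:budget}. Visiting all tasks in all rounds adds $O(\log^3 n)$.

Lowering an edge by $u$ levels causes $O(u)$ updates to the forests and their copies. In each layer, each of the $O(k)$ edges that is deleted, found, or made present causes $O(\Lambda)$ updates and lookups. Each such operation costs $O(\log n)$, for a total of $O((\delta+k\Lambda^2)\log n)$.

\emph{Span.} A round consists of a constant number of sorts, prefix sums, and parallel calls to the operations of Lemma~\ref{lem:forest}. Its span is $O(\Gamma)$. The same bound holds for removing $D$ and for updating the frozen copies.
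\end{proof}

\section{Parallel fully dynamic MSF}\label{sec:full}

\subsection{Parallel batch-dynamic MSF}

We maintain $|E_i|\le2^i$ by periodically rebuilding layers. A rebuilt layer takes the entire current MSF as its base forest. Its forests span all of $V$, so we rebuild it by applying only the differences. For this purpose we keep the sets $\Delta_i=F_0\setminus B_i$ and update them whenever $F_0$ changes. We also keep $F_0$ in an RC tree that supports path maxima, with degrees reduced as in Lemma~\ref{lem:forest} and with auxiliary edges lighter than all real ones.

A batch of deletions is handled by the algorithm of Section~\ref{sec:delete}. A batch $U$ of $k$ insertions is handled as follows.
\begin{enumerate}
\item Let $F^*=\MSF(F_0\cup U)$. Compute $U\cap F^*$ and the set $Z=F_0\setminus F^*$ of evicted edges. Note that $|Z|\le k$.
\item Delete $Z$ using Section~\ref{sec:delete}, and put $U^+=U\cup Z$.
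\item Find the least $i$ with $|U^+|+\sum_{h\le i}|E_h|\le2^i$. Move $U^+$ and $E_0,\dots,E_{i-1}$ into $E_i$. Record the change of $F_0$ to $F^*$ in the RC tree and in all sets $\Delta_h$.
\item Compute $X^*=(U^+\cup X_0\cup\dots\cup X_i)\setminus F^*$. For each $h\le i$, remove all stored edges from layer $h$. Then link $\Delta_h$ into all forests of that layer as base edges, and empty $\Delta_h$.
\item Set $X_i=X^*$. Give each of these edges level $\lceil\log s\rceil$, where $s$ is the size of its component in $F^*$.
\end{enumerate}
Step 2 ensures that no base edge is evicted from the MSF, which is what preserves \eqref{eq:base}.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that maintains the MSF of an initially empty $n$-vertex graph under batches of edge insertions and deletions. After $O(n\log^2 n)$ work for initialization, a batch of $k$ updates takes $O(k\log^3 n)$ amortized work and $O(\log^2 n\,(\log\log n)^4)$ worst-case span. Between batches the data structure occupies $O(m+n\log^2 n)$ space.
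\end{theorem}
\begin{proof}
A mixed batch can be split into deletions followed by insertions. Deletions are correct by Theorem~\ref{thm:dec}.

\emph{Correctness of insertion.} The index $i$ exists because $n^2\le2^L$. After Step~3, the graph $H_h$ is the whole new graph for every $h\le i$, so $F_h=F^*$. Steps 3--5 leave the layers above $i$ unchanged.

After Step~2, every base edge is an edge of the original $F_0$ outside $Z$, and hence belongs to $F^*$. Step~4 therefore makes $B_h=F^*$ for all $h\le i$, and \eqref{eq:base} holds.

For $h<i$, the new $X_h$ is empty by definition. The new $X_i$ must be $(E_i\cup F_{i+1})\setminus F^*$. Each edge of this set is in $U^+$ or was a non-base edge of some $E_h\cup F_{h+1}$ with $h\le i$, so it is in $X^*$. Conversely, each $X_h$ with $h\le i$ was contained in $E_h\cup\dots\cup E_i\cup F_{i+1}$. So the two sets are equal.

All of $F^*$ is now base in layer $i$. For $f\in X^*$, the set $C_i(f)$ is therefore the component of $f$ in $F^*$, and Step~5 assigns the correct levels. Since $|F_{i+1}|\le|F^*|$, we also have
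\begin{equation}\label{eq:size}
|X^*|=|E_i|+|F_{i+1}|-|F^*|\le2^i .
\end{equation}

\emph{Step 1.} We use a simple form of the compressed path trees of~\cite{ABT20}. Mark the $O(k\log n)$ RC-tree ancestors of the endpoints of $U$, and consider the unmarked children of marked nodes. A cycle of $F_0\cup U$ uses no edge of a child with one boundary vertex. It can cross a child with two boundary vertices only along the path between them.

Discard the children of the first kind. Replace each child of the second kind by a single edge that stands for the heaviest edge on its path. Then add $U$. An edge is outside the MSF exactly when it is heaviest on some cycle, so a static MSF computation on these $O(k\log n)$ edges yields $Z$ and $U\cap F^*$. This takes $O(k\log^2 n)$ work and $O(\log n)$ span.

\emph{Work.} Let one credit pay for $O(\log n)$ work. For a large constant $c$, we keep
\begin{itemize}
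\item $\Lambda+\ell_h(f)$ credits on each $f\in X_h$,
\item $\Lambda$ credits on each edge of $\Delta_h$, and
\item $c(L-h)\Lambda$ credits on each edge of $E_h$.
\end{itemize}
Outside Steps 4 and 5, a batch adds $O(k)$ edges to each $X_h$ and each $\Delta_h$. These edges need $O(k\Lambda^2)$ credits in total. The decrease of levels releases the $\delta$ credits required by Theorem~\ref{thm:dec}. Each of the at most $2k$ edges of $U^+$ receives $c(L+1)\Lambda$ credits.

Step~4 performs $O(\Lambda)$ operations for each edge of $X_h$ or $\Delta_h$ with $h\le i$, which that edge's credits pay for. It also performs one lookup for each edge of $U^+$.

By the minimality of $i$, Step~3 moves more than $2^{i-1}$ edges into $E_i$ from $U^+$ and the lower sets. This releases at least $c\Lambda2^{i-1}$ credits. By \eqref{eq:size}, they pay for the move, for Step~5, and for the credits placed on the new $X_i$.

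A batch is thus charged $O(k\Lambda^2)$ credits and $O(k\log^3 n)$ further work. Its amortized work is $O(k\log^3 n)$.

\emph{Span.} A call to the deletion algorithm has span $O(\Gamma\log n)$. All other steps process the layers and forests in parallel and have span $O(\Gamma)$.

\emph{Space.} There are $O(\log^2 n)$ forests. Apart from its items, each uses $O(n)$ space and is initialized in $O(n)$ work. Each stored edge contributes $O(1)$ items, and $|X_h|\le|E_h|+n$. Each $\Delta_h$ has fewer than $n$ edges. The total is $O(m+n\log^2 n)$.
\end{proof}

Running the algorithm on one processor gives the following.

\begin{corollary}\label{cor:seq}
Fully dynamic MSF has a deterministic sequential algorithm with $O(\log^3 n)$ amortized update time.
\end{corollary}

Suppose single-linkage HAC runs until all similarities are below $\theta$. Two vertices end in the same cluster exactly when the MSF for the negated similarities joins them by a path whose similarities are all at least $\theta$. A path-maximum query on $F_0$ tests this.

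\begin{corollary}\label{cor:hac}
Single-linkage graph HAC supports batches of edge updates within the bounds of Theorem~\ref{thm:main}. Whether two vertices share a cluster at a given threshold can be decided in $O(\log n)$ work.
\end{corollary}

\subsection{Example}

To see how edges pass between layers, consider four vertices $a,b,c,d$. Insert the edges $ab,bc,cd,ad$ with weights $1,2,3,5$ as one batch. They enter $E_2$. The path $a,b,c,d$ becomes the base forest of layers $0$, $1$, and $2$, and $X_2=\{ad\}$. Next insert $ac$ with weight $4$. It enters $E_0$, and $X_0=\{ac\}$.

Now delete $bc$. Layer $2$ finds $ad$ and hands it to layer $1$, which also finds it and hands it to layer $0$. Layer $0$ finds the lighter edge $ac$ and keeps $ad$ as a stored non-tree edge. Each layer receives at most one edge, and none is rebuilt.

\section{Conclusion}

We gave a deterministic batch-dynamic MSF algorithm with $O(\log^3 n)$ amortized work per update and $O(\log^2 n\,(\log\log n)^4)$ span per batch. It improves the previous parallel algorithm in both measures and also improves the sequential amortized bound.

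The main remaining question is whether $O(\log^2 n)$ work per update is possible, as it is for connectivity. Our analysis charges each update for $O(\log^2 n)$ pairs of a layer and a level, at $O(\log n)$ work each, and we do not know how to reduce either factor. It would also be interesting to combine polylogarithmic span with worst-case work bounds like those of~\cite{MPY26}.

\end{document}
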